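\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}[thm]{Assumption}
\newtheorem*{main}{Main Theorem (Uniformization of Sobolev 3-orbifolds)}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\OO{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\NN{{\mathcal N}}
\def\D{\partial}
\def\eps{\varepsilon}
\def\Si{\Sigma}
\def\Om{\Omega}
\def\WL{W^1L^{2,1}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Geometrization of $3$-dimensional orbifolds\\ of Sobolev class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the orbifold theorem remains true when the local groups act by
homeomorphisms of class $W^{1,p}$, $p>2$, and we construct wild orbifolds of
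class $W^{1,2}$. More precisely, local integrability of $\Phi(|Dg|)$ excludes
wildness if and only if $\int_1^\infty t\,\Phi(t)^{-1}dt<\infty$. It follows
that every finite group of bilipschitz or quasiconformal homeomorphisms of
$S^3$ is topologically conjugate to a subgroup of $O(4)$.
\end{abstract}

\tableofcontents

\section{Introduction}

A 3-orbifold looks locally like the quotient of an open subset of $\R^3$ by a
finite group. One normally requires this group to act linearly or, which is
locally the same, smoothly. If it is only a group of homeomorphisms, we speak
of a \emph{$C^0$-orbifold}. A $C^0$-orbifold is \emph{tame} if it is
isomorphic to a smooth orbifold, and \emph{wild} otherwise. Wild orbifolds
exist, and they carry no geometric structure: Bing \cite{Bi1} found an
involution of $S^3$ which fixes a wild sphere, and Montgomery and Zippin
\cite{MZ} found one which fixes a wild circle.

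The main theorem of Boileau, Leeb and Porti \cite{BLP} states that a compact
connected orientable small smooth 3-orbifold with non-empty ramification locus
is geometric. It implies Thurston's orbifold theorem. Perelman's Ricci flow
with surgery has since given a second proof \cite{KLo}, as well as the
linearity of all smooth finite group actions on $S^3$ \cite{DL}.

Much less is known about how far the smoothness hypothesis can be relaxed.
Pardon \cite{Pa} proved that every continuous action of a finite group on a
3-manifold is a uniform limit of smooth actions. Grillet \cite{Gr} proved
tameness for finite cyclic groups of $(1+\frac1{4000})$-bilipschitz
homeomorphisms of a closed 3-manifold. D.~H.~Hamilton announced that
quasiconformal reflections are tame, but the proof seems to be unpublished, see
\cite{Gr}. Answering a question from \cite{HS}, Freedman and Starbird \cite{FS}
showed that no conjugate of Bing's particular involution is quasiconformal, or
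even H\"older. In the opposite direction, Onninen and Pankka \cite{OP}
constructed wild involutions of class $W^{1,p}$ for every $p<2$.

In this article we find the exact Sobolev threshold. A $C^0$-orbifold is said
to be of a given class if, in some atlas, the elements of the local groups
belong to this class. We write $\WL$ for the class of maps whose weak
derivative lies locally in the Lorentz space $L^{2,1}$. It contains
$W^{1,p}_{loc}$ for all $p>2$, and hence all locally Lipschitz and all
quasiconformal maps of 3-dimensional domains.

\begin{main}
Let $\OO$ be a 3-dimensional $C^0$-orbifold of class $W^{1,p}$ for some $p>2$
or, more generally, of class $\WL$. Then $\OO$ is tame. In particular, if
$\OO$ is compact, connected, orientable, irreducible and topologically
atoroidal, with non-empty ramification locus, then $\OO$ is geometric.
\end{main}

The first assertion needs neither compactness nor orientability. The second
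one covers small orbifolds, and it follows from the first one and \cite{BLP}.

\begin{cor}\label{cor:act}
A finite group of homeomorphisms of class $\WL$ of a smooth 3-manifold is
topologically conjugate to a group of diffeomorphisms. In particular, every
finite group of bilipschitz or quasiconformal homeomorphisms of $S^3$ is
topologically conjugate to a subgroup of $O(4)$.
\end{cor}

The regularity hypothesis is optimal. For a non-decreasing function
$\Phi:[0,\infty)\to(0,\infty)$, let $W^{1,\Phi}$ be the class of maps
$g\in W^{1,1}_{loc}$ such that $\Phi(|Dg|)$ is locally integrable.

\begin{thm}[Sharpness]\label{thm:sharp}
If $\int_1^\infty t\,\Phi(t)^{-1}dt=\infty$, then $S^3$ has an orientation
preserving and an orientation reversing wild involution of class $W^{1,\Phi}$.
In particular, there are such involutions of class $W^{1,2}$.
\end{thm}

\begin{cor}\label{cor:orlicz}
All 3-dimensional $C^0$-orbifolds of class $W^{1,\Phi}$ are tame if and only if
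\begin{equation}\label{eq:cal}
\int_1^\infty \frac{t}{\Phi(t)}\,dt<\infty .
\end{equation}
\end{cor}

Freedman and Starbird conjecture that a subexponential modulus of continuity
already forces tameness \cite[Conjecture 1]{FS}. Corollary~\ref{cor:act}
proves the Lipschitz and the quasiconformal case of their conjecture. Our
method needs curves with rectifiable images, and we do not prove the conjecture
for general H\"older actions.

Here is the plan of the article. Section~\ref{sec:orb} contains the
definitions, the results which we quote, and the proofs of the corollaries.

Section~\ref{sec:fam} provides the main tool, a weighted form of the
equivariant Dehn lemma and sphere theorem for PL actions. Any finite family of
discs spanning a curve can be traded for an \emph{invariant} family of
\emph{disjoint} discs, without increasing the average number of intersections
with any single edge of an invariant triangulation.

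The main theorem is proved in Section~\ref{sec:main}. It rests on an
\emph{avoidance theorem}, which removes certain discs and spheres from the fixed
set of a Sobolev action. From this we verify the classical tameness criteria
for mirrors and axes, and then we treat arbitrary local groups.

The avoidance theorem is proved in Section~\ref{sec:avoid}. The idea is the
following. In an invariant stack of disjoint discs, the fixed set is confined
to a bounded number of layers. So there is a disc in the stack which can be
reached from the fixed set only by crossing a definite proportion of the stack.
On the other hand, the Sobolev condition lets us surround the fixed set by a
graph whose points are joined to it by paths with short translates. These paths
cross only a small proportion of the stack. Hence some disc misses the graph,
and such a disc can be pushed off the fixed set. Counting intersections with a
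family of parallel discs is a familiar way to study the geometry of specific
wild sets, see \cite{FSk,FS}. The weighted Dehn lemma is what allows us to work
without any description of the wild set.

Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:wild}.

\section{Orbifolds of low regularity}\label{sec:orb}

\subsection{Basic definitions}

A 3-dimensional \emph{$C^0$-orbifold} is a metrizable space with an atlas of
charts $U/G$. Here $U$ is a connected open subset of $\R^3$ or of a closed half
space, $G$ is a finite group of homeomorphisms of $U$, and the changes of charts
lift locally to homeomorphisms. No regularity is required of these lifts. An
\emph{isomorphism} is a homeomorphism which lifts locally to homeomorphisms of
charts. For smooth orbifolds we use the terminology of \cite[Section 2]{BLP}.

All groups are finite and all actions are effective. An action is
\emph{locally linear at $x$} if the stabilizer $G_x$ acts linearly in some
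topological chart centered at $x$. We write $GA$ for the union of the
translates of a set $A$. A \emph{round ball} is an open Euclidean ball.

A function $w\geq0$ on a bounded set belongs to $L^{2,1}$ if
$\int_0^\infty\vol\{w>t\}^{1/2}dt<\infty$ or, equivalently, if
\begin{equation}\label{eq:lor}
\sum_{k\geq0}2^k a_k^{1/2}<\infty,\qquad a_k=\vol\{2^k<w\leq2^{k+1}\}.
\end{equation}
A map $g\in W^{1,1}_{loc}$ is of class $\WL$ if $|Dg|$ is locally in $L^{2,1}$.
This class is invariant under locally bilipschitz changes of coordinates.

\subsection{Results from the literature}

Besides the sphere theorem \cite[Theorem 4.3]{He}, we use the following facts.

\begin{itemize}
\item[(F1)] \emph{Triangulation and smoothing} \cite{Mo1,Bi2,KL,La}.
Every 3-manifold has a PL and a smooth structure, unique up to isomorphism.
Homeomorphisms of PL 3-manifolds can be approximated by PL homeomorphisms in the
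strong $C^0$ topology, and locally tame closed sets are tame. A locally linear
action on a 3-manifold is PL for some PL structure and smooth for some smooth
structure. Likewise, a $C^0$-orbifold with locally linear charts is tame.

\item[(F2)] \emph{Fixed sets} (Newman, Smith; see \cite{Bo}).
A non-trivial periodic homeomorphism of a connected manifold has nowhere dense
fixed set. Let $g$ be a homeomorphism of prime order of a connected oriented
3-manifold. If $g$ preserves orientation, then $\Fix(g)$ is a 1-manifold; on
$S^3$ it is empty or a circle. Otherwise $g$ is an involution and $\Fix(g)$ is
a manifold whose components are points and surfaces.

\item[(F3)] \emph{Approximation} \cite[Theorem 1.1 and Remark 1.3]{Pa}.
A continuous action on a PL 3-manifold can be approximated by PL actions in
the strong $C^0$ topology. If it is PL near a closed invariant set, the
approximations can be chosen to agree with it near this set.

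\item[(F4)] \emph{Linearization} \cite{MB,BLP,DL,La}.
Smooth and PL actions on $S^2$, $S^3$ and the closed 3-ball are equivalent to
orthogonal actions.

\item[(F5)] \emph{Tame surfaces} \cite{Bi3}.
Let $F$ be a surface which is a closed subset of a 3-manifold. Suppose that
every neighborhood $O$ of a point $q\in F$ contains a neighborhood $O'$ of $q$
such that all loops in $O'-F$ contract in $O-F$. Then $F$ is locally flat.

\item[(F6)] \emph{Tame curves} \cite{BW,Can}.
Let $F\subset S^3$ be a simple closed curve. Suppose that every sufficiently
small open neighborhood $O$ of a point $q\in F$ contains a neighborhood $O'$ of
$q$ such that all loops in $O'-F$ which are null-homologous in $O-F$ contract
in $O-F$. Then $F$ is tame.

\item[(F7)] \emph{Rotations} \cite{Mo2}.
An orientation preserving periodic homeomorphism of $S^3$ whose fixed set is a
tame circle is simplicial for some triangulation of $S^3$.
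\end{itemize}

We record two standard consequences. By (F1), \emph{a PL structure on an open
subset $O$ of a 3-manifold extends to the whole manifold}. Indeed, approximate
the identity of $O$ by a homeomorphism which is PL from a global structure to
the given one, so closely that it extends by the identity outside $O$, and use
it to transport the global structure. By (F4), \emph{a PL action on
$S^2\times[0,1]$ preserving both boundary spheres is conjugate to a product
action}. To see this, cone off one boundary sphere. The cone and the resulting
ball are two invariant regular neighborhoods of the cone point, so they differ
by an invariant collar.

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:act} from the main theorem]
The quotient is a $C^0$-orbifold of class $\WL$, so it is tame. Thus the action
is smooth for some smooth structure, and by (F1) this structure is diffeomorphic
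to the given one. On $S^3$ we then apply (F4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orlicz}]
Condition \eqref{eq:cal} is equivalent to $\sum 4^k/\Phi(2^k)<\infty$. Since
\[
\sum 2^ka_k^{1/2}\leq\Big(\sum\Phi(2^k)a_k\Big)^{1/2}
\Big(\sum 4^k/\Phi(2^k)\Big)^{1/2},
\]
it implies $W^{1,\Phi}\subset\WL$, and the main theorem applies. The converse is
Theorem~\ref{thm:sharp}.
\end{proof}

\section{Invariant families of discs and spheres}\label{sec:fam}

Let $W$ be a compact orientable triangulated 3-manifold, not necessarily
connected. Let $G$ act simplicially on $W$, and freely on the set of
tetrahedra. Surfaces in $W$ are PL, properly embedded and in general position
with respect to the triangulation. The \emph{weight vector} $w(S)$ of a surface
$S$ has one entry for each edge $e$, namely the number of points of $S\cap e$.
Inequalities between vectors are understood entry by entry.

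We fix a class $\cA$ of surfaces of one of two types.
\begin{itemize}
\item[(D)] $T$ is a torus in $\D W$ with $gT\neq T$ for $g\neq1$, and
$\gamma\subset T$ is a normal simple closed curve meeting each edge at most
once. The class $\cA$ consists of the discs whose boundary is normally isotopic
to $\gamma$.
\item[(S)] $\lambda:H_2(W;\Z/2)\to\Z/2$ is a $G$-invariant homomorphism. The
class $\cA$ consists of the spheres $S\subset\Int W$ with $\lambda(S)=1$. In
this case $g\cA=\cA$ for all $g$.
\end{itemize}

\begin{thm}[Weighted equivariance]\label{thm:weight}
Let $\Si_1,\dots,\Si_n\in\cA$. Then there are $N\geq1$ and pairwise disjoint
surfaces $S_{g,k}\in g\cA$, where $g\in G$ and $1\leq k\leq N$, whose union $S$
is $G$-invariant and satisfies
\[
w(S)\leq\frac Nn\sum_{g\in G}\sum_{j=1}^n w(g\Si_j).
\]
\end{thm}

Without the inequality, this is a form of the equivariant Dehn lemma and sphere
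theorem, see \cite{MY,Du,JR}. The cut and paste operations in the proof are the
classical ones of Dehn, Kneser and Haken. Invariance will come from averaging
weight vectors.

\subsection{Uncrossing}

\begin{lem}\label{lem:uncross}
Let $S_i\in g_i\cA$, $1\leq i\leq m$, have disjoint boundaries. Then there are
pairwise disjoint surfaces $S_i'\in g_i\cA$ with $\D S_i'=\D S_i$ and
$\sum w(S_i')\leq\sum w(S_i)$.
\end{lem}

\begin{proof}
By induction we may assume that $S_1,\dots,S_{m-1}$ are disjoint. After a small
perturbation, $S_m$ meets them transversally in circles which miss the
1-skeleton. We show how to lower the number of these circles without increasing
the total weight vector.

Let $\alpha\subset S_m$ be an innermost disc, with $\D\alpha\subset S_j$, and
let $\beta\subset S_j$ be a disc bounded by $\D\alpha$. In case (S) there are
two such discs. Since $\lambda(S_j)=1$, one of them satisfies
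$\lambda(\alpha\cup\beta)=0$, and we take this one. Exchange $\alpha$ and
$\beta$, and pull the two surfaces apart along $\D\alpha$:
\[
S_j^*=(S_j-\beta)\cup\alpha,\qquad S_m^*=(S_m-\alpha)\cup\beta .
\]
Boundaries, values of $\lambda$ and the total weight vector are unchanged. The
surface $S_j^*$ is embedded and disjoint from the other $S_i$, $i<m$. The
surface $S_m^*$ meets these $m-1$ surfaces in fewer circles than before, but it
may be only immersed. Its double curves are the circles of
$\Int\beta\cap S_m$. They are simple and pairwise disjoint, they miss the other
surfaces, and each has two circles as its preimage.

We remove the double curves one by one. If the two preimage circles bound
disjoint discs in the domain, as they always do in case (S), we exchange the
images of these discs and pull the two sheets apart. This changes neither the
weight vector nor the class mod 2. Otherwise the circles are nested in a disc,
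and we discard the annulus between them. In both cases we get an immersed
surface of the same type with fewer double curves, and these have the same
properties as before. No weight increases, and no new intersection with the
other surfaces appears. In the end $S^*_m$ is embedded.
\end{proof}

\subsection{Proof of the weighted equivariance theorem}

\emph{Step 1: An invariant minimal vector.}
A set of vectors with non-negative integer entries has only finitely many
minimal elements (Dickson's lemma). So there is a finite subset
$\cA_0\subset\cA$ such that the weight vector of each member of $\cA$ dominates
that of a member of $\cA_0$. The Minkowski sum
\[
\Pi=\sum_{g\in G}\operatorname{conv}\,w(g\cA_0)
\]
is a $G$-invariant rational polytope. The vector
$u_0=\frac1n\sum_{g,j}w(g\Si_j)$ is invariant and rational, and it dominates a
point of $\Pi$. Hence $\Pi_0=\{u\in\Pi: u\leq u_0\}$ is a non-empty invariant
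rational polytope. So is the face of $\Pi_0$ on which the sum of the entries is
least. Averaging a vertex of this face over $G$, we find an invariant rational
point $u$ in it.

\emph{Step 2: Realization by disjoint surfaces.}
For a suitable $N$, the vector $Nu$ is the total weight vector of a family
consisting of $N$ members of $g\cA$ for each $g\in G$. In case (D) we make their
boundaries disjoint by normal isotopies. By Lemma~\ref{lem:uncross} there is a
disjoint family of the same kind whose union $S$ satisfies $w(S)\leq Nu$. For
\emph{every} such family, $w(S)/N$ dominates a point of $\Pi$, which then lies
in $\Pi_0$. By the choice of $u$,
\begin{equation}\label{eq:exact}
w(S)=Nu .
\end{equation}

\emph{Step 3: Normal position.}
Among these families choose one which has the fewest circles of intersection
with the interiors of triangles. We may compress a member of the family along
a disc whose interior misses $S$, and keep the piece which has non-empty
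boundary in case (D), or $\lambda=1$ in case (S). No weight increases in this
process.

Compressing along innermost discs, we see that $S$ meets no triangle in a
circle. The components of the intersection of $S$ with a tetrahedron are planar
and have non-empty boundary. If some were not discs, we could compress along a
curve parallel to an innermost one of their boundary curves. Both resulting
pieces would meet the 1-skeleton, so discarding one would contradict
\eqref{eq:exact}. Finally, suppose that $S$ meets a triangle in an arc with both
ends on one edge. This edge does not lie in $\D W$, because a member of the
family meets a boundary edge at most once. Pushing an outermost such arc across
the edge again contradicts \eqref{eq:exact}.

\emph{Step 4: Invariance.}
By Step 3, the arcs of $S$ in a triangle are determined, up to normal isotopy,
by the weights of its three sides. We space the points of $S$ evenly on each
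edge and make these arcs straight. Since $Nu$ is invariant, the intersection of
$S$ with the 2-skeleton is now invariant. In each tetrahedron, $S$ consists of
disjoint discs, which are determined up to isotopy by their boundaries. We keep
them in one tetrahedron of each orbit and use their translates in the others.
Then $S$ is invariant, and $w(S)=Nu\leq Nu_0$. \qed

\subsection{Invariant balls}

For a PL action on a connected 3-manifold, every compact invariant PL
3-submanifold has an invariant triangulation in which finitely many given
subpolyhedra are subcomplexes, cf.\ \cite{La}. After a barycentric subdivision,
the action on the tetrahedra is free by (F2). So Theorem~\ref{thm:weight}
applies. If $\psi$ is a second action of $G$, we write $\psi_g$ for its
elements, and we keep the notation $gx$ and $GA$ for the given action.

\begin{lem}\label{lem:ball}
Let $G$ act on a connected open set $U\subset\R^3$ and fix $q$. Let $\Si$ be a
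locally flat sphere enclosing $q$, such that $G\Si$ lies in a round ball
$\Om\subset U$. Let $O$ be a neighborhood of $G\Si$. Suppose that the action
$\psi$ on $U$ is sufficiently close to the given one, and is PL for some PL
structure on a $\psi$-invariant neighborhood of $\Si$. Then $O$ contains a PL
sphere which bounds a $\psi$-invariant ball containing $q$.
\end{lem}

\begin{proof}
We may assume that $O$ lies in $\Om$ and misses a round ball about $q$, and
that this ball contains the $\psi$-orbit of $q$. Approximate $\Si$ by a PL
sphere, and let $W\subset O$ be a thin invariant regular neighborhood of its
$\psi$-orbit. Let $\lambda$ be the winding number about $q$ mod 2. It is
invariant, because 2-cycles in $W$ bound in $\Om\subset U$. By
Theorem~\ref{thm:weight} there is an invariant family of disjoint spheres in $W$
enclosing $q$. The action permutes the nested balls which they bound, and so it
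preserves each of them.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

By (F1), we have to show that a finite group of homeomorphisms of class $\WL$
of a connected open set $U\subset\R^3$ is locally linear. This also covers
charts at the boundary: we double such a chart and add the reflection in the
boundary to the group.

We begin with groups of prime order. It will be useful to allow finitely many
points at which no regularity is assumed.

\begin{ass}\label{ass}
The group $G$ has prime order and acts on a connected open set $U\subset\R^3$
with fixed set $F$. Its elements are of class $\WL$ near all but finitely many
points of $F$.
\end{ass}

\begin{thm}[Avoidance]\label{thm:avoid}
Under Assumption~\ref{ass}, let $O$ be an invariant open set contained in a
round ball $\Om\subset U$.
\begin{itemize}
\item[(a)] If $\Si\subset O$ is a tame disc with
$\Si\cap g\,\D\Si=\emptyset$ for all $g\neq1$, then $\D\Si$ contracts in $O-F$.
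\item[(b)] Let $G=\{1,g\}$ and $x\in U-O$. Suppose that $x$ and $gx$ are joined
by a path in $\R^3-(F\cap O)$. If $O$ contains a PL sphere separating $x$ from
$gx$, then so does $O-F$.
\end{itemize}
\end{thm}

The proof is given in Section~\ref{sec:avoid}. It is the only place where the
Sobolev condition is used.

\subsection{Reflections}

\begin{prop}\label{prop:refl}
Under Assumption~\ref{ass}, the action is locally linear at every point where
$F$ is 2-dimensional.
\end{prop}

\begin{proof}
We have $G=\{1,g\}$, and we may shrink $U$ so that $F$ is a surface. We check
the hypothesis of (F5) at $q\in F$. Near $q$ the surface has two sides, and $g$
exchanges them. Otherwise the map which equals $g$ on one side and the identity
on the other would contradict (F2).

Let $D_1\subset F$ be a closed disc neighborhood of $q$. Let $\Om\subset U$ be
an arbitrarily small round ball about $q$ with $F\cap\Om\subset D_1$ and
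$D_1\not\subset\Om$. Choose in turn an invariant open neighborhood
$O_1\subset\Om$ of $q$, a round ball $\Om_1\subset O_1$ about $q$, a closed disc
neighborhood $D\subset F\cap\Om_1$ of $q$, and a smaller round ball $\Om_0$
about $q$ with $F\cap\overline\Om_0\subset\Int D$.

Let $\gamma$ be a loop in $U-F$, so close to $q$ that $\gamma$ and $g\gamma$ lie
in $\Om_0$, on opposite sides of $F$. Pick $x\in\gamma$ and put
$O=O_1-G\gamma$. We cap off $D$ by a singular disc in the shell
$\Om_1-\overline\Om_0$. This gives a singular sphere in $O$ whose winding numbers
about $x$ and $gx$ differ mod 2. By the sphere theorem, $O$ contains a PL sphere
separating $x$ from $gx$. The disc $D_1$ does not separate $\R^3$, so
Theorem~\ref{thm:avoid}(b) provides such a sphere in $O-F$.

This sphere bounds a ball $B\subset\Om$ which contains $\gamma$ or $g\gamma$.
The connected set $D_1$ misses $\D B$ and leaves $\Om$, so $B\cap F=\emptyset$.
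Hence $\gamma$ contracts in $G\Om-F$. By (F5), $F$ is locally flat. A half space
chart on one side of $F$, together with its image under $g$, is a linear chart.
\end{proof}

\subsection{Rotations}

\begin{prop}\label{prop:alg}
Under Assumption~\ref{ass}, suppose that $G$ preserves orientation. Let $O_*$ be
an open neighborhood of $q\in F$ contained in a round ball $\Om\subset U$. Then
there is a round ball $\Om_0$ about $q$ such that every loop in $\Om_0-F$ which
is null-homologous in $O_*-F$ contracts in $O_*-F$.
\end{prop}

\begin{proof}
Choose an invariant open neighborhood $O\subset O_*$ of $q$ and a round ball
$\Om_1$ about $q$ with $\overline\Om_1\subset O$. Choose a round sphere $\Si_0$
about $q$ with $G\Si_0\subset\Om_1$, a compact neighborhood
$O_0\subset\Om_1-\{q\}$ of $G\Si_0$, and a round ball $\Om_0$ about $q$ which
misses $O_0$. Let $\gamma\subset\Om_0-F$ be a loop which bounds a 2-chain with
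compact support $Z\subset O_*-F$, where $\gamma\subset Z$.

\emph{Step 1: Small spheres with disjoint traces on $F$.}
Each $y\in F\cap\overline\Om_1$ is the center of a round sphere whose orbit lies
in a round ball in $O-\gamma$. This orbit misses a small closed ball about $y$.
Finitely many of these closed balls, $A_1,\dots,A_m$, cover
$F\cap\overline\Om_1$ by their interiors. Let $\Si_1,\dots,\Si_m$ be the
corresponding spheres.

We perturb them, one after the other, to PL spheres whose traces $\Si_i\cap F$
are totally disconnected and pairwise disjoint. The traces already constructed
are disjoint compact totally disconnected subsets of PL spheres, so they lie in
finitely many disjoint tiny PL balls. We push $\Si_i$ off these balls. Since $F$
is a 1-manifold, only countably many of the nearby parallel copies of $\Si_i$
contain an arc of $F$, and we take one which does not.

As $G\Si_i\cap F=\Si_i\cap F$, the sets $G\Si_i$ have compact neighborhoods
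$O_i$ with $O_i\cap O_j\cap F=\emptyset$ for $1\leq i<j\leq m$. We may assume
that $O_i$ misses $A_i$ and lies in a round ball in $O-\gamma$. Let $\NN$ be a
closed invariant neighborhood of $F$ in $U$ which misses the compact sets
\[
Z,\qquad \overline\Om_1-\bigcup\Int A_i,\qquad O_i\cap O_j\quad(1\leq i<j\leq m).
\]

\emph{Step 2: Contracting $\gamma$ for an approximating action.}
Pull back a PL structure from the manifold $(U-F)/G$ to $U-F$, and extend it to
$U$. By (F3) there is a nearby action $\psi$, PL for this structure, which
agrees with the given action outside $\NN$. Its fixed set $F'$ lies in $\NN$. By
Lemma~\ref{lem:ball} there are $\psi$-invariant PL balls $B_0,\dots,B_m$ with
$\D B_i\subset O_i$ and
\[
\Om_0\subset B_0\subset\Om_1,\qquad A_i\subset B_i\subset O-\gamma\quad(i\geq1).
\]
By (F4), $\psi$ acts on each of them as a group of rotations. Hence
$\pi_1(B_i-F')\cong\Z$, the isomorphism being the linking number with $F'$ in
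$\Om$, and $B_i-F'$ retracts onto $\D B_i-F'$.

Since $Z$ misses $F'$, the loop $\gamma$ bounds a singular disc in $B_0-F'$. We
compose this disc successively with the retractions for $B_1,\dots,B_m$, each
extended by the identity. We obtain a singular disc $f$, bounded by $\gamma$ and
disjoint from $F'$, with image in
\[
X=X_0\cup\D B_1\cup\dots\cup\D B_m,\qquad
X_0=\overline\Om_1-\bigcup_{i\geq1}\Int B_i .
\]

\emph{Step 3: Removing the disc from $F$.}
For $i\geq1$ the compact set $\D B_i\cap\NN$ is $\psi$-invariant, and it misses
$X_0$ and the other spheres in $X$. Let $R_i\subset\D B_i$ be a compact
$\psi$-invariant PL subsurface which contains this set in its interior and still
misses $X_0$ and the other spheres. Near $R_i$ the space $X$ is a surface, so we
can make $f$ transverse to the curves $\D R_i$. Their preimage consists of
circles, and the part of the domain outside the outermost circles is mapped into
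$O-\NN$. It remains to contract the image of each outermost circle in $O-F$.
This image is a loop in a component $c$ of some $\D R_i$.

Suppose that $c$ separates the two fixed points of $\psi$ on $\D B_i$. Then $c$
has linking number $\pm1$ with $F'$. Our loop contracts in $\Om-F'$, so it has
degree zero and contracts in $c$.

Otherwise $c$ bounds a disc $\Delta\subset\D B_i$ without fixed points. The
curves $\psi_gc$ are equal to $c$ or disjoint from it, so $\Delta$ and
$\psi_g\Delta$ are disjoint or nested. For $g\neq1$, Brouwer's fixed point
theorem excludes the second possibility. Since $c$ lies outside $\NN$, we have
$gc=\psi_gc$, and so $\Delta\cap gc=\emptyset$. By Theorem~\ref{thm:avoid}(a),
$c$ contracts in $O-F$.
\end{proof}

\begin{prop}\label{prop:rot}
Let $G$ be a cyclic group of orientation preserving homeomorphisms of class
$\WL$ of a connected open set $U\subset\R^3$. Suppose that $F=\Fix(G)$ is a
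1-manifold and that $G$ acts freely on $U-F$. Then the action is locally linear.
\end{prop}

\begin{proof}
We first extend the germ of the action at $q\in F$ to $S^3$. Let $C\subset F$ be
a tiny closed arc whose interior $C^\circ$ contains $q$. As above, give $U$ a PL
structure for which the action is PL on $U-F$. The set
\[
K=\{x\in U-C:\ d(Gx,C)\leq d(Gx,F-C)\}
\]
is invariant, closed in $U-C$ and disjoint from $F$, and $K\cup C$ is a
neighborhood of $C^\circ$. Apply (F3) to $U-C$ and $K$, with an error which is
small and tends to zero at $C$. The resulting action extends to an action $\psi$
on $U$ which fixes $C$, is PL on $U-C$, and agrees with the given action near
$C^\circ$. By Lemma~\ref{lem:ball}, $C$ lies in the interior of a
$\psi$-invariant ball with PL boundary. We attach the cone over this boundary to
the ball, and obtain an action on $S^3$ which is PL on $S^3-C$.

Let $J$ be the fixed set in $S^3$ of a subgroup of prime order. It is a circle
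containing $C$. The group $G$ acts on $J$ and fixes an arc, so it fixes all of
$J$. The sets $C^\circ$ and $J-C$ have disjoint open neighborhoods. We put the
Euclidean PL structure on the first one, keep the present structure on the second
one, and extend to a PL structure on $S^3$. In its charts, the subgroup satisfies
Assumption~\ref{ass} near every point of $J$, the exceptional points being the
endpoints of $C$. By Proposition~\ref{prop:alg} and (F6), $J$ is tame. By (F7)
the action on $S^3$ is simplicial for some triangulation, so it is locally linear
at $q$.
\end{proof}

\subsection{Non-isolated fixed points}

\begin{prop}\label{prop:noniso}
Let $H$ be a finite group of homeomorphisms of class $\WL$ of a connected open
set $U\subset\R^3$, and let $x$ be a non-isolated point of $\Fix(H)$. Then $H$
acts linearly in some chart centered at $x$.
\end{prop}

\begin{proof}
Let $H^+$ be the orientation preserving subgroup. If it is trivial, we apply
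(F2) and Proposition~\ref{prop:refl}. So let $H^+\neq1$. We will use that a
periodic homeomorphism of a connected 1-manifold with a non-isolated fixed point
is the identity.

\emph{Step 1: $H^+$ is cyclic.}
By (F3) and Lemma~\ref{lem:ball}, $H^+$ has an effective orientation preserving
PL action on a 2-sphere, so it is isomorphic to a subgroup of $SO(3)$. If it is
not cyclic, it contains a dihedral group $D$ of order $2p$, with $p\geq2$ prime.
Let $\Gamma$ be the fixed set of a normal subgroup of order $p$ of $D$. Then $D$
preserves $\Gamma$ and hence fixes it near $x$. Every $h\in D-\{1\}$ has prime
order. By Proposition~\ref{prop:rot}, it is a rotation about $\Gamma$ in some
chart at $x$.

Let $\vartheta:O-\Gamma\to\R/\Z$ be the angular coordinate of one of these
charts, restricted to a small connected invariant neighborhood $O$ of $x$. Each
$h\in D$ preserves linking numbers with $\Gamma$, so $\vartheta\circ h-\vartheta$
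lifts to a real function $u_h$. The functions $u_{kh}-u_k\circ h-u_h$ are
constant. Hence $\vartheta'=\vartheta+\frac1{|D|}\sum_k u_k$ satisfies
$\vartheta'\circ h=\vartheta'+\chi(h)$ for a homomorphism $\chi:D\to\R/\Z$. For
$h\neq1$ the map $\vartheta'$ has degree $\pm1$ on a small $h$-invariant meridian
of $\Gamma$, so it is not $h$-invariant. Thus $\chi$ is injective and $D$ is
cyclic, a contradiction.

\emph{Step 2: $H^+$ is linear.}
A subgroup of prime order of $H^+$ is normal in $H$, so $H$ fixes its axis
$\Gamma$ near $x$. It follows that all these axes agree near $x$. After
shrinking $U$, the group $H^+$ acts freely on $U-\Gamma$, and
Proposition~\ref{prop:rot} applies.

\emph{Step 3: The case $H\neq H^+$.}
By Step 2, $U/H^+$ is a manifold in which $\Gamma$ is locally flat. The group
$H/H^+$ acts on it by an orientation reversing involution which fixes $\Gamma$.
Near $x$ its fixed set is therefore a surface $F$, which $\Gamma$ divides into
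two half discs. By Proposition~\ref{prop:refl}, $F-\Gamma$ is locally flat.

We check (F5) at the points of $\Gamma$. A small loop which misses $F$ has
linking number zero with $\Gamma$, so it bounds a small singular disc missing
$\Gamma$. Make this disc transverse to $F-\Gamma$. The outermost circles of
intersection contract in small subsets of the open half discs, and we push these
contractions off $F$ using a collar. So $F$ is locally flat, and the involution is
a linear reflection in some chart. By the Schoenflies theorem in the mirror, we may
assume that $\Gamma$ is a straight line. Near $x$, the group $H$ consists of all
lifts of this reflection and of the identity to the cyclic cover branched along
$\Gamma$. This is a linear dihedral action.
\end{proof}

\subsection{Isolated fixed points and conclusion}

Let $G$ be a finite group of homeomorphisms of class $\WL$ of $U$. Let $I$ be
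the set of points $x$ which are isolated in $\Fix(G_x)$. By
Proposition~\ref{prop:noniso}, the action is locally linear on $U-I$.

The set $I$ has no accumulation point in $U$. Otherwise some sequence of distinct
points of $I$, all with the same stabilizer $H$, would converge to a non-isolated
point of $\Fix(H)$. Near such a point, $\Fix(H)$ is a manifold of positive
dimension by Proposition~\ref{prop:noniso}, and it has no isolated points.

Let $x\in I$. By (F1), the action is PL for some PL structure on $U-I$. We apply
Lemma~\ref{lem:ball} to $G_x$, with $\psi$ equal to the given action, and obtain a
sequence of disjoint nested invariant PL spheres which converge to $x$. On the
shell between two consecutive spheres the action is a product. Hence a
neighborhood of $x$ is equivariantly homeomorphic to the cone over an action on
$S^2$, and this cone is linear by (F4).

So the action is locally linear everywhere. This proves the main theorem,
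assuming Theorem~\ref{thm:avoid}. \qed

\section{The avoidance theorem}\label{sec:avoid}

In this section we prove Theorem~\ref{thm:avoid}. We work under
Assumption~\ref{ass}, and PL refers to the Euclidean structure. For a path $c$ in
$U$ we put
\[
\ell(c)=\sum_{g\in G}\operatorname{length}(g\circ c).
\]

\subsection{Short cubes}

A closed cube $Q\subset U$ is \emph{$\delta$-short} if
\begin{itemize}
\item[--] any two points of $\D Q$ are joined in $\D Q$ by a polygonal path $c$
with $\ell(c)<\delta$, and
\item[--] for every point $x$ of a face, $\ell([x,z])<\infty$ for almost all
points $z$ of this face.
\end{itemize}
A point $q\in F$ is \emph{good} if it is not isolated in $F$ and if, for every
$\delta>0$, it is the center of arbitrarily small $\delta$-short cubes. Since $F$
is a manifold, it meets the boundary of every small cube about a good point.

The estimate in the next proof is the classical one behind the continuity of
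planar functions with gradient in $L^{2,1}$, cf.\ \cite{Cal,KKM}.

\begin{lem}\label{lem:good}
The points of $F$ which are not good form a set of 1-dimensional Hausdorff
measure zero.
\end{lem}

\begin{proof}
The isolated and the exceptional points are countable. So it suffices to work in
a bounded open set on which $w=\sum_g|Dg|$ satisfies \eqref{eq:lor}. Put
$E_k=\{2^k<w\leq2^{k+1}\}$. The function
\[
h=\sum_{a_k>0}2^ka_k^{-1/2}\,1_{E_k}
\]
is integrable. Hence $\int_{B(q,r)}h=o(r)$ for all $q$ outside a set of
1-dimensional measure zero \cite[Section 2.4.3]{EG}. By Fubini's theorem, such a
point $q$ is the center of arbitrarily small cubes $Q$ with $\int_{\D Q}h\leq1$.
We may also require that each $g$ is of class $W^{1,1}$ on the faces of $Q$, with
derivative bounded by $|Dg|$, and that the sets $E_k$ with $a_k=0$ meet $\D Q$ in
area zero.

Let $A$ be a face, $s$ its side length, $x\in A$, and let $b_k$ be the area of
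$A\cap E_k$. The integral of $|y-x|^{-1}$ over a planar set of area $b$ is at
most $2\sqrt{\pi b}$. Using polar coordinates about $x$ and then the
Cauchy--Schwarz inequality, we get for every $m\geq0$
\begin{align*}
\frac1{s^2}\int_A\ell([x,z])\,dz&\leq\int_A\frac{w(y)}{|y-x|}\,dy
\leq 2\sqrt\pi\Big(2^ms+\sum_{k\geq m}2^{k+1}b_k^{1/2}\Big)\\
&\leq 2\sqrt\pi\Big(2^ms+2\Big(\sum_{k\geq m}2^ka_k^{1/2}\Big)^{1/2}\Big).
\end{align*}
For $m$ large and then $s$ small, this is less than $\delta/6$. Then any two
points of a face are joined, through a suitable third point $z$, by a path with
$\ell<\delta/3$. Hence $Q$ is $\delta$-short.
\end{proof}

\subsection{A graph around the fixed set}\label{sec:cage}

We treat (a) and (b) together. In case (a) we may assume that $\Si$ is PL, since
the hypothesis and the conclusion are stable under small perturbations. In case
(b), let $\Si$ be the given sphere and $\alpha$ the given path from $x$ to $gx$.

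Thicken $\Si$ to a PL product $P=\Si\times[-1,1]\subset O$. In case (a), enlarge
$\Si$ slightly to a disc $\Si^+$, extend the product, and consider the solid torus
\[
V=(\Si^+-\Int\Si)\times[-1,1]\subset O.
\]
If it is thin enough, then $gV\cap(P\cup V)=\emptyset$ for $g\neq1$. In
particular $GV\cap F=\emptyset$. In case (b) we put $V=\emptyset$.

For $v\in\R^3$ with $|v|\leq1$, define $\theta_v(y,u)=u-\langle v,y\rangle$ on
$P$. These functions are PL and have a common Lipschitz constant $L$. By
Lemma~\ref{lem:good} there is a compact set $C\subset(-1,1)$ of measure $|C|>0$
such that all points of $F\cap(\Si\times C)$ are good. We fix $\eta,\delta>0$ with
\begin{equation}\label{eq:eta}
\frac{2L\delta}{|C|}<\eta<\frac1{2|G|},
\end{equation}
and put $K=G(\Si\times C)\cup GV$.

We cover $F\cap O$ by the interiors of a family of closed cubes, centered on $F$,
which lie in $O-GV$ and are locally finite in $O$. In case (b) they are to miss
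$\alpha$. Cubes whose center is not in $K$ are chosen disjoint from $K$. The
other centers are good, and there we choose $\delta$-short cubes whose boundary
meets $F$. Let $Y$ be the union of the cubes. Its frontier $\D Y$ in $O$ misses
$F$. We triangulate $\D Y$ so that each simplex lies in a face of a cube.

Call an edge of $\D Y$ \emph{active} if it meets $K$. There are finitely many
active edges, and each lies in a face of a $\delta$-short cube. Let $K'\subset O$
be a compact neighborhood of $K$ which misses all other edges.

For each active edge $e$, choose a thin convex double pyramid
$\Lambda_e\subset O-(F\cup GV)$ with axis $e$. It is to meet the other edges and
the other pyramids only in the endpoints of $e$. In the face containing $e$, we
join these endpoints by a path $b_e$ made of two segments, with
$\ell(b_e)<\infty$, which lies in $\Int\Lambda_e$ apart from its endpoints. Cut
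$b_e$ into finitely many pieces with $\ell<\delta$. Join the initial point of
each piece to $F$ by a polygonal path with $\ell<\delta$ in the boundary of the
cube, stopping at the first point of $F$.

In this way we obtain finitely many polygonal paths $c_i$ in $O-GV$ with
$\ell(c_i)<2\delta$. The path $c_i$ starts at a point $q_i\in F$, does not meet
$F$ again, and ends with one of the pieces. Together, these final pieces make up
the paths $b_e$. The points $q_i$ and the endpoints of the pieces will be called
\emph{marked points}.

\subsection{Passing to a PL action}

Put $\Si_{t,v}=\theta_v^{-1}(t)$. Choose $\eps\in(0,1)$ so small that, for
$t\in C$ and $|v|\leq\eps$, this surface is a graph over all of $\Si$ and
$G\Si_{t,v}\subset\Int K'$. We write $\#(c,S)$ for the number of times at which a
path $c$ lies on a surface $S$.

\begin{lem}\label{lem:sample}
There are surfaces $\Si_1,\dots,\Si_n$ among these $\Si_{t,v}$ such that:
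\begin{itemize}
\item[(i)] $\frac1n\sum_{g,j}\#(gc_i,\Si_j)\leq\eta$ for every $i$;
\item[(ii)] no $\Si_j$ meets the orbit of a marked point;
\item[(iii)] for every $i$ and every time $s$, there is at most one pair $(g,j)$
with $gc_i(s)\in\Si_j$.
\end{itemize}
\end{lem}

\begin{proof}
We choose the parameters $(t_j,v_j)$ independently and uniformly in
$C\times\{|v|\leq\eps\}$. For each $v$, Banach's formula for the variation of a
continuous function gives
\[
\int_C\sum_g\#(gc_i,\Si_{t,v})\,dt\leq L\,\ell(c_i)<2L\delta .
\]
By \eqref{eq:eta} and the law of large numbers, (i) holds almost surely for large
$n$. A given point lies on $\Si_{t,v}$ with probability zero. This yields (ii).
As there are only finitely many times at which a translate of $c_i$ meets $\Si_j$,
it also excludes two pairs with different $j$ in (iii).

It remains to exclude that two distinct points $gc_i(s)=(y,u)$ and
$g'c_i(s)=(y',u')$ lie on the same surface $\Si_{t,v}$. This requires $y\neq y'$,
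and then it confines $(t,v)$ to an affine 2-plane in $\R^4$. If $c_i$ is
parametrized by $\ell$, this plane depends on $s$ in a locally Lipschitz way. So
the union of these planes has measure zero.
\end{proof}

Let $\psi$ be a PL action on $U$ very close to the given one, as provided by
(F3). We adapt the paths to it. Suppose that $gc_i(s)\in\Si_j$. Let $B$ be a
small cube about this point which $\Si_j$ divides into two parts. By (iii), we
may assume that $B$ misses the other surfaces, and that the other translates of
$B$ miss all the surfaces. Take a small time interval about $s$ on which $gc_i$
stays in $\Int B$. These choices are made before choosing $\psi$. If $\psi$ is
close enough, they have the same properties for $\psi$, and outside the chosen
intervals all $\psi$-translates of $c_i$ miss the surfaces. On our interval we
replace $\psi_gc_i$ by a polygonal path in $B$ with the same endpoints which
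crosses $\Si_j$ at most once, transversally and in the interior of a triangle.
We change $c_i$ accordingly.

This gives polygonal paths $c_i'$ in $O-V$, as close to $c_i$ as we wish and
unchanged near the times of the marked points, with
\begin{equation}\label{eq:few}
\frac1n\sum_{g,j}\#(\psi_gc_i',\Si_j)\leq\eta .
\end{equation}
Their final pieces make up paths $b'_e$ which join the endpoints of $e$ through
$\Int\Lambda_e$.

Take a thin $\psi$-invariant regular neighborhood of the $\psi$-orbit of
$V\cup\bigcup\Si_j$, and remove from it the interiors of the solid tori
$\psi_gV$. Call the result $W$. For $\psi$ close enough to the given action, we
have:
\begin{itemize}
\item[--] $W\subset K'$, and $\psi_gV\cap(P\cup V)=\emptyset$ for $g\neq1$;
\item[--] the $\psi$-orbit of each $q_i$ lies in a round ball which misses
$W\cup V$;
\item[--] in case (b), the points $gx$ and $\psi_gx$ lie in a round ball which
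misses $W$.
\end{itemize}

Triangulate $W$ invariantly so that the parts of the paths $c'_i$ in $W$ are edge
paths. In case (b) we use the class (S), where $\lambda$ is the sum of the winding
numbers about $x$ and $gx$ mod 2. It is invariant, as in Lemma~\ref{lem:ball}. In
case (a) we use the class (D) with $T=\D V$. To obtain $\gamma$, we make $\D\Si$ a
full subcomplex of $T$ and take a boundary curve of a thin regular neighborhood of
it. We isotope the discs $\Si_j$ near $T$, away from the translates of the paths,
so that they are bounded by $\gamma$. In both cases, a small perturbation puts the
$\Si_j$ in general position without affecting \eqref{eq:few}.

Theorem~\ref{thm:weight} now gives a $\psi$-invariant union $S\subset W$ of
disjoint surfaces $S_{g,k}$, $1\leq k\leq N$, such that
\begin{equation}\label{eq:cross}
\#(c_i',S)\leq\eta N\qquad\text{for all }i .
\end{equation}

\subsection{A surface which misses the paths}

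\begin{lem}\label{lem:miss}
Some component $S_0$ of $S$ misses all paths $c_i'$. In case (a) it can be chosen
with boundary on $\D V$.
\end{lem}

\begin{proof}
\emph{Case (b).} The $2N$ spheres separate $x$ from $gx$, so they are linearly
ordered. For $y\in U-S$, let $h(y)$ be the number of spheres separating $y$ from
$x$. The spheres bound balls in $\Om\subset U$, and $\psi_g$ permutes these balls.
Hence $h(\psi_gy)=2N-h(y)$. Since no sphere separates $q_i$ from $\psi_gq_i$, we
get $h(q_i)=N$. So all paths start in the middle region. By \eqref{eq:cross},
together they meet at most $2\eta N<2N$ spheres.

\emph{Case (a).} The $N$ discs $S_{1,k}$ are bounded by parallel longitudes of
$V$. They divide $S^3-V$ into $N$ cyclically ordered regions, where
$S^3=\R^3\cup\{\infty\}$. Let $X$ be the union of $V$ and these discs. For
$g\neq1$, the connected set $\psi_gX$ misses $X$, so it lies in one region. Call a
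region \emph{exceptional} if it contains $\infty$ or one of these sets. At most
$|G|$ regions are exceptional.

We claim that each $q_i$ lies in an exceptional region. Suppose that $q_i$ lies in
a region $R$ which is not exceptional, and let $g\neq1$. Then
$\overline R\subset\Om$, and $\psi_gq_i\in R\cap\psi_gR$. The frontier of
$\psi_gR$ lies in $\psi_gX$, which misses $R$. Hence $R\subset\psi_gR$. As
$\psi_g$ has finite order, $R=\psi_gR$. This is impossible, because the two sets
have disjoint frontiers.

The paths miss $V$. By \eqref{eq:cross}, the paths which start in a given region
reach at most $\eta N$ discs in each of the two directions. Altogether they meet
at most $2|G|\eta N<N$ discs.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:avoid}}

The surface $S_0$ lies in $K'$, so it misses the inactive edges of $\D Y$. Let $e$
be an active edge. The path $b'_e$ contains a properly embedded arc
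$\beta\subset\Lambda_e$ with $\D\beta=\D e$, and $S_0$ misses $\beta$. This arc may
be knotted. Still, $\Lambda_e-\beta$ retracts onto
$\D\Lambda_e-\D e\cong S^1\times\R$. Indeed, the circle coordinate extends because
its cohomology class is the restriction of the linking number with $\beta$, and
the real coordinate extends by Tietze's theorem.

We apply these retractions to $S_0$. The result is a singular surface $f$ which
misses the entire 1-skeleton of $\D Y$. It is homotopic to $S_0$ in $O$, relative
to the boundary. Make $f$ transverse to the open triangles of $\D Y$. Then
$f^{-1}(\D Y)$ is a finite union of circles, each of which is mapped into a single
triangle. Recall that these triangles miss $F$, and that $F\cap O\subset\Int Y$.

In case (a), the boundary of $f$ lies in $V$, hence outside $Y$. We cut along the
outermost circles and cap them off in their triangles. This gives a singular disc
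in $O-F$. Its boundary is homotopic to $\D\Si$ in $V$, so $\D\Si$ contracts in
$O-F$.

In case (b), we cut along all circles and cap off both sides in the triangles. This
writes the homology class of $f$ as a sum of classes of singular spheres, each of
which lies in $Y$ or in $O-\Int Y$. The intersection number of $f$ with the path
$\alpha$ is odd, and the spheres in $Y$ miss $\alpha$. So some singular sphere in
$O-F$ has odd intersection number with $\alpha$. By the sphere theorem, there is an
embedded PL sphere in $O-F$ with the same property. It separates $x$ from $gx$. \qed

\section{Wild involutions at the critical exponent}\label{sec:wild}

We prove Theorem~\ref{thm:sharp}. The nested solid tori and the shrinking argument
are those of Bing \cite{Bi1} and Montgomery--Zippin \cite{MZ}, which also underlie
the examples in \cite{OP}. Our observation is that the shrinking can be carried out
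by sliding along curves, and that a slide costs arbitrarily little energy because
curves have zero capacity. Vanishing capacity is used in a similar spirit in
\cite{HZ} to construct wild Sobolev embeddings of spheres.

Throughout, $\int_1^\infty t\,\Phi(t)^{-1}dt=\infty$. We measure derivatives in the
round metric. This is no loss, since the hypothesis also holds for
$t\mapsto\Phi(At)$, for every $A>0$.

\subsection{Sliding along a ring}

\begin{lem}\label{lem:cut}
For $A,\eps>0$ there are $\rho\in(0,\eps)$ and a smooth non-increasing function
$a$ on $[0,\infty)$, equal to $1$ near $0$ and to $0$ on $[\rho,\infty)$, such that
\[
\int_0^\rho\Phi(A+A|a'(r)|)\,r\,dr<\eps .
\]
\end{lem}

\begin{proof}
Put $b_k=4^{-k}\Phi(3A2^k)$. Then $\sum1/b_k=\infty$. Choose $k_0\geq0$ with
$2^{-k_0}<\eps$, and then $k_1$ with $Z=\sum_{k=k_0}^{k_1}1/b_k>2/\eps$. Put
\[
x_k=\frac1{Zb_k},\qquad r_k=\sum_{j=k}^{k_1}2^{-j}x_j,\qquad \rho=r_{k_0}.
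\]
We have $\sum x_k=1$ and $\rho\leq2^{-k_0}$. On $[r_{k+1},r_k]$, let $a$ decrease by
$x_k$, be constant near the endpoints, and satisfy $|a'|\leq2^{k+1}$. The integral is
then at most
\[
\sum_k4^kb_k\cdot2^{-k}x_k\cdot r_k=\frac1Z\sum_k2^kr_k\leq\frac2Z<\eps.\qedhere
\]
\end{proof}

Let $\sigma$ be a smooth involution of $S^3$ conjugate to a rotation by $\pi$ or to
a reflection in a 2-sphere. A \emph{ring} for $\sigma$ is a smooth invariant knot
whose orientation is reversed by $\sigma$. A ring $K$ has tubular coordinates
$(z,s)\in D^2\times\R/2\pi\Z$, with $D^2\subset\mathbb C$, in which
\[
\sigma(z,s)=(\bar z,-s)\quad\text{(rotation)},\qquad
\sigma(z,s)=(z,-s)\quad\text{(reflection)}.
\]
For small $r>0$ and for $b$ slightly larger than $\pi/2$, consider the curves
\[
K_0(t)=(r\cos t,\ b\sin t),\qquad K_1(t)=(r\,\zeta(t)\cos t,\ \pi+b\sin t),
\]
where $\zeta(t)=e^{ib\sin t}$ for a rotation and $\zeta(t)=i$ for a reflection. They
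are disjoint rings, and $\sigma$ acts on both by $t\mapsto-t$. Their lifts to
$D^2\times\R$ form an infinite chain in which consecutive curves have linking number
$\pm1$.

Now split $K$ into any two arcs $I_0$ and $I_1$. Choose a smooth isotopy
$(\beta_u)_{u\in[0,1]}$ of the circle, with $\beta_0$ the identity, such that
$\beta_1$ maps $[-\frac\pi2,\frac\pi2]$ to $I_0$. With $a$ as in
Lemma~\ref{lem:cut}, put
\[
h(z,s)=(z,\beta_{a(|z|)}(s)),\qquad\sigma'=h\sigma h^{-1}.
\]
The smooth involution $\sigma'$ preserves the tube $Y=\{|z|\leq\rho\}$ and equals
$\sigma$ outside it. Its second coordinate is $\beta_u(-\beta_u^{-1}(s))$ with
$u=a(|z|)$. So $|D\sigma'|\leq A+A|a'(|z|)|$ on $Y$, where $A$ does not depend on
$a$. Since also $\int_0^\rho|a'|\,r\,dr\leq\rho$, we can make $Y$ arbitrarily thin and
\begin{equation}\label{eq:energy}
\int_Y\big(1+|D\sigma|+|D\sigma'|+\Phi(|D\sigma'|)\big)
\end{equation}
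arbitrarily small. After this we choose $r$ and $b$. The curves $hK_0$ and $hK_1$
are rings for $\sigma'$ in $\Int Y$, which we call the \emph{children} of $K$. As
$r\to0$ and $b\to\pi/2$, they converge uniformly to the arcs $I_0$ and $I_1$, each
traversed back and forth.

\subsection{Proof of Theorem~\ref{thm:sharp}}

Let $\sigma_0$ be the rotation by $\pi$ or the reflection. Start with a knotted
ring, for instance the union of an arc containing a small trefoil with its image.
At stage $n$ we have a smooth involution $\sigma_n$ and $2^n$ disjoint rings. We
slide along all of them, in disjoint tubes, and obtain $\sigma_{n+1}$ and $2^{n+1}$
children. Let $Y_n$ be the union of the tubes. We arrange that
$Y_{n}\subset\Int Y_{n-1}$ and that the integrals \eqref{eq:energy} at stage $n$ add
up to at most $2^{-n}$.

\emph{Step 1: Shrinking.}
Let $B$ and $B'$ be disjoint closed balls. For a closed curve $K$, let $\nu(K)$ be
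the largest $k$ such that $K$ contains $2k$ cyclically ordered points lying
alternately in $B$ and $B'$. This number is finite. By compactness, it does not
increase under sufficiently small uniform perturbations.

If a ring $K$ has $\nu(K)=k\geq1$, then exactly $2k$ components of $K-(B\cup B')$
join the two balls. Split $K$ at a point of the first and a point of the $(k+1)$-st
of them. Each of the two arcs, traversed back and forth, has $\nu=k-1$. So we can
choose children with $\nu\leq k-1$. If $\nu(K)=0$, we can keep $\nu=0$. After
finitely many stages no ring meets both balls, and if the tubes are thin enough,
then no tube does.

We do this in turn for a sequence of pairs $(B,B')$ such that any two distinct
points lie in the two balls of some pair. Then every nested sequence of tubes
intersects in a single point. So the diameters of the tubes tend to zero uniformly,
and $C=\bigcap Y_n$ is a Cantor set. It has measure zero.

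\emph{Step 2: The limit.}
For $m\geq n$, the involution $\sigma_m$ preserves each tube of $Y_n$ and equals
$\sigma_n$ outside $Y_n$. Hence the $\sigma_n$ converge uniformly to an involution
$\sigma$ which fixes $C$ pointwise and equals $\sigma_0$ outside $Y_0$. By the bound
on \eqref{eq:energy}, they also converge in $W^{1,1}$. Since $\sigma=\sigma_{n+1}$ on
$Y_n-Y_{n+1}$, the same bound gives $\int\Phi(|D\sigma|)<\infty$.

\emph{Step 3: Wildness.}
The boundary of each component of $Y_n-\Int Y_{n+1}$ is incompressible. To see this,
lift a compressing disc to $D^2\times\R$. A disc for the outer torus would separate
two consecutive curves of the infinite chain, although they are linked. The boundary
of a disc for an inner torus would have linking number zero with the core of this
torus and with its neighbor in the chain, so it would be inessential.

As $Y_0$ is knotted, van Kampen's theorem shows that $\pi_1(\D Y_0)$ injects into
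$\pi_1(S^3-C)$. If $\sigma$ were tame, $C$ would lie in a tame circle or a tame
sphere. It could then be covered by finitely many disjoint tame balls of arbitrarily
small diameter, and $S^3-C$ would be simply connected. Hence $\sigma$ is wild.

For the last assertion of the theorem, take $\Phi(t)=1+t^2$. \qed

\end{document}
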